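\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}

\begin{document}

\title{Linnik's exponent is less than two for almost all moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that there is a constant $\delta>0$ such that, for almost all integers $q$ and for almost all primes $q$, every reduced residue class modulo $q$ contains a prime $p\leq q^{2-\delta}$. This goes beyond the exponent $2$ given by the generalized Riemann hypothesis.
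\end{abstract}

\maketitle

\section{Introduction}

For $(a,q)=1$, write $P(a,q)$ for the smallest prime in the class $a$ modulo $q$. Linnik \cite{Lin} showed that $P(a,q)\ll q^{L}$ for some absolute constant $L$. The generalized Riemann hypothesis (GRH) gives
\[P(a,q)\leq(\phi(q)\log q)^{2}\]
for $q>3$, by Lamzouri, Li, and Soundararajan \cite{LLS}, and Bruna \cite{Bru} showed that the exponent $2+\varepsilon$ already follows from the generalized Lindel\"of hypothesis. A proof of GRH has since been announced by Alp\"oge; see Liu \cite{Liu} for a written account. However, even the inequality $P(a,q)<q^{2}$, conjectured by Schinzel and Sierpi\'nski \cite{SS} and by Kanold \cite{Kan}, is not known to follow from GRH.

In this article we go below the exponent $2$ for almost all moduli, simultaneously for all residue classes. We use neither GRH nor any zero-free half-plane.

\begin{thm}\label{main}
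There is an absolute constant $\delta>0$ such that, for every $A>0$, the inequality
\[\max_{(a,q)=1}P(a,q)\leq q^{2-\delta}\]
holds for all but $O_{A}(Q(\log Q)^{-A})$ integers $q\leq Q$, and for all but $O(Q^{1-\delta})$ primes $q\leq Q$.
\end{thm}

In fact, each class contains a positive proportion of the expected number of primes.

\begin{thm}\label{count}
There is an absolute constant $\delta>0$ such that, for $A>0$, $x$ large and $Q\leq x^{1/2+\delta}$, all but $O_{A}(Q(\log x)^{-A})$ moduli $Q<q\leq 2Q$ satisfy
\[\min_{(a,q)=1}\pi(x;q,a)\geq\frac{x}{50\,\phi(q)\log x}.\]
\end{thm}

The main ingredient is a bilinear estimate beyond the range of the large sieve. For a finitely supported sequence $f$, put
\[E^{*}(f;q)=\frac{1}{\phi(q)}\max_{(a,q)=1}\Big|\sum_{\substack{\chi\md q\\ \chi\ \mathrm{primitive}}}\ov{\chi}(a)\sum_{n}f(n)\chi(n)\Big|.\]

\begin{thm}\label{bilinear}
Fix $0<\varepsilon<1/100$, and let $\delta>0$ be sufficiently small in terms of $\varepsilon$. Suppose that
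\[x^{7/16+\varepsilon}\leq N\leq x^{1/2-\varepsilon},\qquad x^{1/2-\delta}\leq Q\leq x^{1/2+\delta}.\]
If $\alpha$ and $\beta$ are bounded by $1$ and supported on $[1,2x/N]$ and $[1,N]$ respectively, then their Dirichlet convolution satisfies
\[\sum_{Q<q\leq 2Q}E^{*}(\alpha*\beta;q)\ll_{\varepsilon,\delta}x^{1-\delta/3}.\]
\end{thm}

Here is the idea. Put $M\approx x/N$ and $R=M/Q$. If $\alpha*\beta$ is biased on a class $a_{q}$ modulo $q$, then $\alpha$ is biased on the classes $a_{q}\ov{n}$ with $n\leq N$. These are progressions of about $R$ terms. The large sieve allows a proportion $1/R$ of all such progressions to be biased, and for $Q>x^{1/2}$ ours are slightly sparser than that. We therefore pass to a fourth moment, which requires saving more than a factor $R$ in a count of four-term linear patterns. We do not attempt this for $\alpha$ itself. Instead we replace $\alpha$ by a dual function, which is an average over $q$ of $q$-periodic functions. Periodicity saves a factor $R$, and Weil's bound for the sets $\{a_{q}\ov{n}:n\leq N\}$ saves a little more. A lower bound sieve then detects the primes.

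The method gives neither an asymptotic formula nor a result for an individual modulus, and we have not optimized $\delta$. The constants in $O_{A}$ are ineffective because we appeal to the Siegel--Walfisz theorem, which is not needed for the statement about prime moduli.

The closest earlier work is due to Maynard \cite[Corollary 1.4]{May}. He proved a lower bound as in Theorem \ref{count} for almost all those $q\leq x^{1/2+\delta}$ that have a divisor in $[x^{2/5+\delta},x^{3/7}]$. For $q>x^{1/2}$ this condition excludes the primes and a positive proportion of all integers, and the factorization is essential to his argument, as it is to those of Zhang \cite{Zha} and Polymath \cite{Pol}. For a fixed integer $a$, general moduli larger than $x^{1/2}$ were treated by Bombieri, Friedlander, and Iwaniec \cite{BFI} and by Mikawa \cite{Mik}, among others, but there the exceptional moduli depend on $a$. Kandhil, Languasco, and Moree \cite{KLM} go beyond the GRH bound under pair correlation hypotheses.

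Several of our tools are adapted from additive combinatorics. These are Gowers's treatment of four-term progressions \cite{Gow}, the pseudorandom majorants and dual functions of Green and Tao \cite{GT}, and the Tomas restriction argument as used by Green \cite{Gre}. The interchange of differencing and averaging in \eqref{interchange} is in the spirit of Peluse and Prendiville \cite{PP}, and Lemma \ref{three} is a simple case of concatenation \cite{TZ,PP}. The sieve is Harman's \cite{Har}, with weights arranged in the manner of Ford and Maynard \cite{FM}.

\subsection*{Notation}

We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, and $q\sim Q$ for $Q<q\leq 2Q$. The symbol $\E_{q}$ is the average over all integers $q\sim Q$. The number of divisors of $n$ is $\tau(n)$, and its least and greatest prime factors are $P^{-}(n)$ and $P^{+}(n)$, with $P^{-}(1)=\infty$ and $P^{+}(1)=1$. We put $\Delta_{t}f(m)=f(m)\ov{f(m+t)}$ and $\Xi_{q}=q^{-1}\Z/\Z$. Denominators of fractions are taken in lowest terms.

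\section{The three tools}

In this section and the next we fix $0<\kappa<1/100$ and take $\delta>0$ sufficiently small in terms of $\kappa$. Let $Q$ be large, and let $M$ be an integer such that $R=M/Q$ satisfies
\begin{equation}\label{range}
Q^{\kappa}\leq R\leq Q^{1/8-\kappa}.
\end{equation}
We write $X\lesssim Y$ if $X\ll_{\kappa,\delta}Q^{C\delta}Y$ with $C$ absolute. This absorbs logarithms and divisor functions. In particular, for $g\geq0$,
\begin{equation}\label{div}
\sum_{0<|r|\leq 6R}\ \sum_{0<|y|\leq 2Q}g(ry)\lesssim\sum_{0<|t|\leq 12M}g(t).
\end{equation}

We use two kinds of functions on $\Z$. For a $q$-periodic function $F(m)=\sum_{\xi\in\Xi_{q}}\wh{F}(\xi)e(\xi m)$, norms and inner products refer to the uniform probability measure on $\Z/q\Z$, and $\|F\|_{U^{2}}^{4}=\sum_{\xi}|\wh F(\xi)|^{4}$. A function $f$ is \emph{local} if it is supported on $[-3M,3M]$. For such $f$ we put $\|f\|_{p}^{p}=M^{-1}\sum_{m}|f(m)|^{p}$, $\wh f(\theta)=M^{-1}\sum_{m}f(m)e(-\theta m)$, and
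\[\|f\|_{U^{2}}^{4}=M\int_{0}^{1}|\wh f|^{4}=\frac{1}{M^{3}}\sum_{t}\Big|\sum_{m}\Delta_{t}f(m)\Big|^{2},\qquad\|f\|_{*}^{4}=\|f\|_{U^{2}}^{4}+\frac{R}{Q}\|f\|_{2}^{4}.\]
Note that $\|f\|_{2}^{2}=M\int_{0}^{1}|\wh f|^{2}$. The two kinds of functions are linked by
\[\Pi_{q}f(a)=\frac{q}{M}\sum_{m\equiv a\md q}f(m)=\sum_{\xi\in\Xi_{q}}\wh f(\xi)e(\xi a),\qquad\langle\Pi_{q}f,F\rangle=\frac{1}{M}\sum_{m}f(m)\ov{F(m)}.\]
We write $\Pi_{q}^{*}f$ for the part of $\Pi_{q}f$ in which $\xi$ has denominator exactly $q$.

Fix a smooth function $W$ with $\one_{[0,1]}\leq W\leq\one_{[-1,2]}$, and let $w(m)=W(m/M)$. A \emph{cutoff} is one of the functions $w$ or $\Delta_{t}w$. Every cutoff $v$ satisfies
\[\wh v(\theta)\ll\omega(\theta):=(1+M\|\theta\|)^{-2}.\]
Lastly, the Fej\'er kernel $\mathcal{F}_{L}(\theta)=\sum_{|l|<L}(1-|l|/L)e(l\theta)$ is non-negative, and is $\gg L$ when $\|\theta\|\leq 1/(2L)$.

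\subsection{Averages over the moduli}

Our first tool expresses that a frequency with large denominator lies close to $\Xi_{q}$ for few moduli $q$.

\begin{lem}\label{avg}
Let $1\leq T\leq R$, let $v$ be a cutoff, and let $f(m)=v(m)\E_{q}\sum_{\xi\in\Xi_{q}}c_{q}(\xi)e(\xi m)$, where $c_{q}(\xi)=0$ if $\xi$ has denominator less than $T$. Then
\[\|f\|_{2}^{2}\ll\frac{1}{T}\E_{q}\sum_{\xi}|c_{q}(\xi)|^{2},\qquad\|f\|_{U^{2}}^{4}\ll\frac{1}{T^{3}}\E_{q}\sum_{\xi}|c_{q}(\xi)|^{4},\qquad\sup|\wh f|\ll\frac{1}{T}\max_{q,\xi}|c_{q}(\xi)|.\]
\end{lem}

\begin{proof}
The fractions with denominator in $[T',2T')$ are $(2T')^{-2}$-separated, and each belongs to $\Xi_{q}$ for $O(Q/T')$ moduli $q\sim Q$. Summing over dyadic $T'$ between $T$ and $2Q$, we find
\begin{equation}\label{farey}
\E_{q}\sum_{\substack{\xi\in\Xi_{q}\\ \text{denominator}\,\geq T}}\omega(\theta-\xi)\ll\sum_{T'}\frac{1}{T'}\Big(1+\frac{T'^{2}}{M}\Big)\ll\frac{1}{T}.
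\end{equation}
Since $\wh f(\theta)\ll\E_{q}\sum_{\xi}|c_{q}(\xi)|\omega(\theta-\xi)$ and $M\int_{0}^{1}\omega\ll1$, the three bounds follow from H\"older's inequality.
\end{proof}

\begin{lem}\label{pair}
Let $f_{q}$ be $q$-periodic, with $\|f_{q}\|_{2}^{2}\lesssim R$ and $\|f_{q}\|_{U^{2}}\lesssim1$. Then
\[\E_{q}\E_{q'}\Big|\frac{1}{M}\sum_{m}w(m)^{2}f_{q}(m)\ov{f_{q'}(m)}\Big|^{2}\lesssim1.\]
In particular, $\|w\,\E_{q}f_{q}\|_{2}\lesssim1$.
\end{lem}

\begin{proof}
The expression in absolute values is $\ll\sum_{\xi,\xi'}|\wh{f_{q}}(\xi)\wh{f_{q'}}(\xi')|\omega(\xi-\xi')$. By Cauchy--Schwarz its square is $\ll Z(q,q')Z(q',q)$, where
\[Z(q,q')=\sum_{\xi\in\Xi_{q}}|\wh{f_{q}}(\xi)|^{2}\sum_{\xi'\in\Xi_{q'}}\omega(\xi-\xi').\]
The inner sum is $\ll(1+R\|q'\xi\|)^{-2}\ll R^{-2}\sum_{L=2^{j}\leq R}L\mathcal{F}_{L}(q'\xi)$. Hence
\[Z(q,q')\ll\frac1R\sum_{|s|\leq R}|C_{q}(q's)|,\qquad C_{q}(t)=\sum_{\xi}|\wh{f_{q}}(\xi)|^{2}e(\xi t).\]
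Separating $s=0$ and using Cauchy--Schwarz and \eqref{div} for the other terms, we obtain $\E_{q'}Z(q,q')^{2}\lesssim R^{-2}\|f_{q}\|_{2}^{4}+\|f_{q}\|_{U^{2}}^{4}\lesssim1$. This proves the lemma.
\end{proof}

\subsection{Three-term patterns}

For local functions $X,Y,Z$ and $r\in\Z^{3}$, let
\[\Lambda_{r}(X,Y,Z)=\frac{1}{MQ}\max_{I}\Big|\sum_{m}\sum_{y\in I}X(m+r_{1}y)Y(m+r_{2}y)Z(m+r_{3}y)\Big|,\]
where $I$ runs over subintervals of $(Q,2Q]$. Among the triples of distinct integers in $[-3R,3R]$, let $\mathcal{R}$ consist of those with no zero entry, and $\mathcal{R}_{0}$ of those with $r_{1}=0$. For a family $\mathbf{X}=(X_{t})_{t\in\Z}$ of local functions, put $\|\mathbf{X}\|_{2}^{2}=M^{-1}\sum_{t}\|X_{t}\|_{2}^{2}$ and $\|\mathbf{X}\|_{*}^{4}=M^{-1}\sum_{t}\|X_{t}\|_{*}^{4}$, and define $\|\mathbf{X}\|_{U^{2}}$ likewise. The point of the next lemma is that, on average over $r$, no power of $R$ is lost.

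\begin{lem}\label{three}
We have
\begin{align}
\frac{1}{R^{2}}\sum_{r\in\mathcal{R}_{0}}\Lambda_{r}(X,Y,Z)&\lesssim\|X\|_{2}\|Y\|_{*}\|Z\|_{*},\label{three-a}\\
\frac{1}{R^{3}Q}\sum_{r\in\mathcal{R}}\ \sum_{0<|h|\leq Q}\Lambda_{r}(X_{r_{1}h},Y_{r_{2}h},Z_{r_{3}h})&\lesssim\|\mathbf{X}\|_{2}\|\mathbf{Y}\|_{*}\|\mathbf{Z}\|_{*}.\label{three-b}
\end{align}
\end{lem}

\begin{proof}
Put $c=r_{2}-r_{1}$, $c'=r_{3}-r_{1}$ and $b=r_{3}-r_{2}$. After translating $m$, Cauchy--Schwarz gives
\[\Lambda_{r}(X,Y,Z)^{2}\leq\frac{\|X\|_{2}^{2}}{MQ^{2}}\sum_{|k|\leq Q}\Big|\sum_{m}\sum_{y\in I\cap(I-k)}\Delta_{ck}Y(m)\,\Delta_{c'k}Z(m+by)\Big|\]
for the maximizing interval $I$. Let $\Psi(\theta)=\sum_{L=2^{j}\leq Q}\mathcal{F}_{L}(\theta)=\sum_{|l|\leq Q}\psi_{l}e(l\theta)$. Then $0\leq\psi_{l}\lesssim1$ and $\Psi(\theta)\gg\min(Q,\|\theta\|^{-1})$, so the double sum over $m$ and $y$ is
\[\ll M^{2}\int_{0}^{1}|\wh{\Delta_{ck}Y}(-\theta)\,\wh{\Delta_{c'k}Z}(\theta)|\,\Psi(b\theta)\,d\theta.\]
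Let $\gamma_{k}=\max(0,1-|k|/(2Q))$. Another application of Cauchy--Schwarz yields
\begin{equation}\label{pointwise}
\Lambda_{r}(X,Y,Z)\ll\|X\|_{2}\,\mathcal{N}(Y;c,b)^{1/4}\mathcal{N}(Z;c',b)^{1/4},
\end{equation}
where
\[\mathcal{N}(Y;c,b)=\frac{1}{MQ^{2}}\sum_{l}\psi_{l}\Sigma_{c}(bl),\qquad\Sigma_{c}(t)=\sum_{k}\gamma_{k}\sum_{m}\Delta_{ck}\Delta_{t}Y(m).\]
The sequence $\gamma_{k}$ is positive definite, so $\Sigma_{c}(t)\geq0$. We may therefore apply \eqref{div} to get
\[\sum_{0<|b|\leq6R}\sum_{l}\psi_{l}\Sigma_{c}(bl)\lesssim R\Sigma_{c}(0)+\sum_{t}\Sigma_{c}(t)=\sum_{k}\gamma_{k}\Big(R\sum_{m}|\Delta_{ck}Y(m)|^{2}+\Big|\sum_{m}\Delta_{ck}Y(m)\Big|^{2}\Big).\]
Now sum over $0<|c|\leq6R$. The terms with $k=0$ give $O(R^{2}M^{2}\|Y\|_{2}^{4})$, and by \eqref{div} the others give $\lesssim RM^{2}\|Y\|_{2}^{4}+M^{3}\|Y\|_{U^{2}}^{4}$. Thus
\begin{equation}\label{concat}
\frac{1}{R^{2}}\sum_{0<|b|,|c|\leq6R}\mathcal{N}(Y;c,b)\lesssim\|Y\|_{*}^{4}.
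\end{equation}
The bound \eqref{three-a} follows from \eqref{pointwise}, \eqref{concat} and H\"older's inequality. For \eqref{three-b} we apply H\"older's inequality in $(r,h)$ with exponents $2,4,4$. For fixed $r_{2}$ and $h$ the pair $(c,b)$ determines $r$, so \eqref{concat} applies to $Y_{r_{2}h}$, and then \eqref{div} handles the sum over $r_{2}$ and $h$. The factor involving $\mathbf{Z}$ is treated in the same way, and the one involving $\mathbf{X}$ needs only \eqref{div}.
\end{proof}

\subsection{Weights from Kloosterman sums}

We call a $q$-periodic function $\nu$ \emph{admissible} if $0\leq\nu\lesssim R$ and, for all $\xi\in\Xi_{q}$ and $t\in\Z$,
\begin{align}
|\wh\nu(\xi)|&\lesssim\one_{\xi=0}+RQ^{-1/2},\label{H1}\\
|\wh{\Delta_{t}\nu}(\xi)|&\lesssim\one_{\xi=0}+\big(R^{2}+R(t,q)^{1/2}\big)Q^{-1/2}.\label{H2}
\end{align}
For a family $(\nu_{q})$, these bounds are understood to be uniform in $q$.

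\begin{lem}\label{weil}
Let $d$ be a squarefree divisor of $q\sim Q$, let $(a,d)=1$, and suppose that $Q/N\lesssim R$. Then there is an admissible $\nu$ with
\[\nu(m)\geq\frac{d}{N}\#\{1\leq n\leq N:mn\equiv a\md d\}\qquad\text{for all }m.\]
\end{lem}

\begin{proof}
Let $\psi(t)=(\sin(\pi t/2)/t)^{2}$. Then $\psi\geq\one_{[0,1]}$, and its Fourier transform $\wh\psi$ on $\mathbb{R}$ vanishes outside $[-1,1]$. Put $J=d/N$, $K_{j}(m)=\one_{(m,d)=1}e(ja\ov m/d)$, where $m\ov m\equiv1\md d$, and
\[\nu(m)=\wh\psi(0)+\sum_{0<|j|\leq J}\wh\psi(j/J)K_{j}(m).\]
If $(m,d)=1$, then Poisson summation gives $\nu(m)=J\sum_{n\equiv a\ov m\md d}\psi(n/N)$. Otherwise $\nu(m)=\wh\psi(0)>0$. So $\nu$ is a majorant, and $\nu\ll1+J\lesssim R$.

Weil's bound states that $\sum_{m}e(f(m)/p)\ll p^{1/2}$, the sum being over the residues that are not poles, if $f\in\mathbb{F}_{p}(X)$ has bounded degree and has a simple pole. The function $j/X-j'/(X+t)$ has a simple pole modulo $p$ unless $p\mid(j,j')$ or $p\mid(j-j',t)$. By the Chinese remainder theorem, the Fourier coefficients of $K_{j}$ and of $K_{j}\ov{K_{j'}(\cdot+t)}$ are therefore
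\[\lesssim d^{-1/2}(j,d)^{1/2}\qquad\text{and}\qquad\lesssim d^{-1/2}(j,d)^{1/2}(j-j',t,d)^{1/2}\]
respectively. Summing over $j$ and $j'$, with $j=j'$ taken separately, gives $\lesssim Jd^{-1/2}$ and $\lesssim(J^{2}+J(t,d)^{1/2})d^{-1/2}$. As $d\leq2Q$, we have $Jd^{-1/2}\lesssim RQ^{-1/2}$ and $J^{2}d^{-1/2}\lesssim R^{2}Q^{-1/2}$, and \eqref{H1} and \eqref{H2} follow.
\end{proof}

We will use these bounds through the following restriction estimate.

\begin{lem}\label{restr}
Let $\mu\geq0$ be $q$-periodic, with $|\wh\mu(\xi)|\leq B\one_{\xi=0}+\eta$ for all $\xi$, where $B,\eta>0$. Then every $q$-periodic $f$ satisfies
\begin{equation}\label{tomas}
\langle\mu,|f|^{2}\rangle\leq B\|f\|_{2}^{2}+\eta\Big(\sum_{\xi}|\wh f(\xi)|\Big)^{2}.
\end{equation}
Moreover, if $F=\mu g$ with $\langle\mu,|g|^{2}\rangle\leq B$, and if $\lambda\geq(2B\eta)^{1/2}$, then $\sum_{|\wh F(\xi)|\geq\lambda}|\wh F(\xi)|^{2}\leq2B^{2}$.
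\end{lem}

\begin{proof}
The first claim follows on expanding the square. For the second, let $f$ be the part of the Fourier series of $F$ with $|\wh F(\xi)|\geq\lambda$, and let $s=\|f\|_{2}^{2}=\langle F,f\rangle$. Then
\[s^{2}\leq B\langle\mu,|f|^{2}\rangle\leq B^{2}s+B\eta s^{2}/\lambda^{2}\leq B^{2}s+s^{2}/2.\qedhere\]
\end{proof}

\section{A bilinear estimate}

In this section we prove Theorem \ref{bilinear}. It is a consequence of the following statement, which involves no multiplicative structure.

\begin{prop}\label{key}
Let $\alpha$ be supported on $[1,M]$, with $|\alpha|\leq1$. There is a decomposition $\alpha=\alpha_{1}+\alpha_{2}$ into local functions such that every admissible family $(\nu_{q})_{q\sim Q}$ satisfies
\[\E_{q}\big\langle\nu_{q},\,|\Pi_{q}^{*}\alpha_{1}|+|\Pi_{q}\alpha_{2}|\big\rangle\lesssim Q^{-\kappa/256}.\]
\end{prop}

\subsection{Removing large Fourier coefficients}

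Write $\alpha(m)=\one_{[1,M]}(m)\sum_{\theta\in\Xi_{M}}c_{\theta}e(\theta m)$. Let $\alpha_{1}$ be the part of this sum with $|c_{\theta}|\geq R^{-5/4}$, and let $\alpha_{2}$ be the rest. Thus $\|\alpha_{1}\|_{2},\|\alpha_{2}\|_{2}\leq1$.

\begin{lem}\label{alpha}
We have
\begin{equation}\label{alpha-a}
\E_{q}\langle\nu_{q},|\Pi_{q}^{*}\alpha_{1}|^{2}\rangle\lesssim R^{-1/2},\qquad\frac{1}{M}\sum_{m}\nu_{q}(m)|\alpha_{2}(m)|^{2}\lesssim1.
\end{equation}
Moreover, there is a local function $b\geq0$ with $\|b\|_{2}^{2}\lesssim R^{-5/2}$ such that, for $-M\leq m\leq2M$,
\begin{equation}\label{alpha-b}
\E_{q}\Big|\Pi_{q}\alpha_{2}(m)-\frac{q}{M}\alpha_{2}(m)\Big|^{2}\lesssim\frac{1}{R}+b(m).
\end{equation}
In particular, $\E_{q}\|\Pi_{q}\alpha_{2}\|_{2}^{2}\lesssim R^{-1}$.
\end{lem}

\begin{proof}
The coefficients $c_{\theta}$ occurring in $\alpha_{1}$ have absolute sum at most $R^{5/4}$. Also, the geometric series gives $\sum_{\xi\in\Xi_{k}}|\wh{\one_{[1,M]}}(\theta-\xi)|\lesssim1$ for $k\leq M$ and all $\theta$. Hence
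\[\sum_{\xi\in\Xi_{q}}|\wh{\alpha_{1}}(\xi)|\lesssim R^{5/4},\qquad\sum_{\xi\in\Xi_{q}}\big|\wh{|\alpha_{1}|^{2}}(\xi)\big|\lesssim R^{5/2},\qquad\sup|\wh{\alpha_{2}}|\lesssim R^{-5/4}.\]
The additive large sieve \cite[Chapter 7]{IK} gives $\sum_{q\sim Q}\|\Pi_{q}^{*}\alpha_{1}\|_{2}^{2}\ll1+Q^{2}/M$. Since $R^{7/2}Q^{-1/2}\leq R^{-1/2}$, the first bound in \eqref{alpha-a} follows from \eqref{H1} and \eqref{tomas}. Expanding $\nu_{q}$ in a Fourier series, we similarly get $M^{-1}\sum_{m}\nu_{q}|\alpha_{1}|^{2}\lesssim1$, and the second bound follows because $|\alpha|\leq1$.

The left-hand side of \eqref{alpha-b} is
\[\ll\frac{1}{QR^{2}}\sum_{y\sim Q}\ \sum_{r,r'\neq0}\alpha_{2}(m+ry)\ov{\alpha_{2}(m+r'y)}.\]
By \eqref{div}, the terms with $r=r'$ contribute $\lesssim R^{-1}$. Let $b(m)$ be the absolute value of the remaining part for $-M\leq m\leq2M$, and let $b(m)=0$ elsewhere. Duality and \eqref{three-a} give $\|b\|_{2}^{2}\lesssim\|\alpha_{2}\|_{*}^{4}\lesssim R^{-5/2}$. The last assertion follows by averaging \eqref{alpha-b} over $1\leq m\leq M$.
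\end{proof}

By Cauchy--Schwarz, \eqref{alpha-a} disposes of $\alpha_{1}$ in Proposition \ref{key}. To treat $\alpha_{2}$, put
\[F_{q}=\frac{\nu_{q}\,\Pi_{q}\alpha_{2}}{\max(1,|\Pi_{q}\alpha_{2}|)},\qquad\mathcal{E}=\E_{q}\langle\Pi_{q}\alpha_{2},F_{q}\rangle=\E_{q}\big\langle\nu_{q},\min(|\Pi_{q}\alpha_{2}|,|\Pi_{q}\alpha_{2}|^{2})\big\rangle,\]
so that $|F_{q}|\leq\nu_{q}$ and
\begin{equation}\label{target}
\E_{q}\langle\nu_{q},|\Pi_{q}\alpha_{2}|\rangle\lesssim\mathcal{E}+\mathcal{E}^{1/2}.
\end{equation}
Let $L_{q}$ be the part of the Fourier series of $F_{q}$ with $|\wh{F_{q}}(\xi)|\geq R^{-5/4}$, and let $H_{q}=F_{q}-L_{q}$. By \eqref{range} we have $RQ^{-1/2}\leq R^{-3}Q^{-4\kappa}$. So Lemma \ref{restr} shows that the numbers $|\wh{F_{q}}(\xi)|^{2}$ exceeding $R^{-3}Q^{-2\kappa}$ have sum $\lesssim1$. The sum of all of them is $\|F_{q}\|_{2}^{2}\lesssim R$. Consequently, using \eqref{tomas} for the last bound on the first line,
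\begin{gather}
\|L_{q}\|_{2}\lesssim1,\qquad\|L_{q}\|_{\infty}\leq\sum_{\xi}|\wh{L_{q}}(\xi)|\lesssim R^{5/4},\qquad\max_{t}\langle\nu_{q}(\cdot+t),|L_{q}|^{2}\rangle\lesssim1,\label{Lq}\\
\|H_{q}\|_{2}^{2}\lesssim R,\qquad\|H_{q}\|_{4}^{4}\lesssim R^{3},\qquad\|H_{q}\|_{\infty}\lesssim R^{5/4},\qquad\|H_{q}\|_{U^{2}}^{4}\lesssim R^{-2}Q^{-\kappa/2}.\label{Hq}
\end{gather}

\subsection{The dual function}

Define
\[D=w\,\E_{q}H_{q},\qquad\mathcal{M}=\E_{q}\|\Pi_{q}D\|_{4}^{4}.\]
By Lemma \ref{alpha} and \eqref{Lq}, the functions $L_{q}$ contribute $\lesssim R^{-1/2}$ to $\mathcal{E}$. The functions $H_{q}$ contribute $M^{-1}\sum_{m}\alpha_{2}\ov{\E_{q}H_{q}}$, whose squared modulus is at most
\[\frac{1}{M}\sum_{m}w(m)|\E_{q}H_{q}(m)|^{2}=\E_{q}\langle\Pi_{q}D,H_{q}\rangle\leq\E_{q}\|\Pi_{q}D\|_{4}\|H_{q}\|_{4/3}.\]
As $\|H_{q}\|_{4/3}\leq\|\nu_{q}\|_{4/3}+\|L_{q}\|_{2}\lesssim R^{1/4}$, we conclude that
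\begin{equation}\label{E-M}
\mathcal{E}\lesssim R^{-1/2}+(R\mathcal{M})^{1/8}.
\end{equation}
We must therefore improve on the bound $R^{-1}$ for $\mathcal{M}$. The next lemma controls its diagonal terms.

\begin{lem}\label{Dnorms}
We have $\|D\|_{2}\lesssim1$, $\|D\|_{*}^{4}\lesssim R^{-2}$ and $\|D\|_{4}^{4}\lesssim R^{3/2}$.
\end{lem}

\begin{proof}
The first two bounds follow from \eqref{Hq}, Lemma \ref{pair}, and Lemma \ref{avg} with $T=1$. For the third, write $D=w\E_{q}F_{q}-w\E_{q}L_{q}$.

Let $S=w\E_{q}\nu_{q}$, so that $S\lesssim R$. By \eqref{H1} we have $\|\nu_{q}\|_{2}^{2}\lesssim R$ and $\|\nu_{q}\|_{U^{2}}\lesssim1$, and Lemma \ref{pair} gives $\|S\|_{2}\lesssim1$. The definition of $F_{q}$, Cauchy--Schwarz and \eqref{alpha-b} yield
\[|w\E_{q}F_{q}|\lesssim S\min(1,|\alpha_{2}|/R)+\big(RS(R^{-1}+b)\big)^{1/2}.\]
Therefore $|w\E_{q}F_{q}|^{4}\lesssim RS|\alpha_{2}|^{2}+S^{2}+R^{4}b^{2}$, and $\|w\E_{q}F_{q}\|_{4}^{4}\lesssim R^{3/2}$ by Lemma \ref{alpha}.

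Next write $w\E_{q}L_{q}=f_{1}+f_{2}$, where $f_{1}$ collects the frequencies of denominator less than $R$. There are at most $R\tau(q)$ of these in $\Xi_{q}$, so $\|f_{1}\|_{\infty}^{2}\lesssim R$ and $\|f_{1}\|_{2}\lesssim1$ by \eqref{Lq}. Also $\|f_{2}\|_{\infty}^{2}\lesssim R^{5/2}$ by \eqref{Lq}, and $\|f_{2}\|_{2}^{2}\lesssim R^{-1}$ by Lemma \ref{avg}. In both cases $\|f_{i}\|_{4}^{4}\lesssim R^{3/2}$.
\end{proof}

The off-diagonal terms will involve the family $\G=(G_{t})$ given by
\begin{equation}\label{Gdef}
G_{t}(m)=\E_{q}\Delta_{t}(wH_{q})(m)=\Delta_{t}w(m)\,\E_{q}\sum_{\xi\in\Xi_{q}}A_{q}(t,\xi)e(\xi m),\qquad A_{q}(t,\xi)=\wh{\Delta_{t}H_{q}}(\xi).
\end{equation}
Note that $G_{t}=0$ for $|t|>3M$ and that $A_{q}(t,\xi)$ is $q$-periodic in $t$. Below, $\E_{t}$ is the average over $t$ modulo $q$, and
\[\lambda=R^{-1}Q^{-\kappa}.\]

\begin{lem}\label{Abounds}
For each $q\sim Q$ and $\xi\in\Xi_{q}$ we have
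\begin{equation}\label{A-a}
\E_{t}|A_{q}(t,\xi)|^{2}\lesssim R^{-2}Q^{-\kappa/2},\qquad\E_{t}|A_{q}(t,\xi)|^{4}\lesssim R^{-2}.
\end{equation}
Moreover, for $p=2$ and $p=4$,
\begin{equation}\label{A-b}
\E_{t}\sum_{\xi:\,|A_{q}(t,\xi)|\geq\lambda}|A_{q}(t,\xi)|^{p}\lesssim1.
\end{equation}
\end{lem}

\begin{proof}
We drop the subscript $q$. By Parseval, $\E_{t}|A(t,\xi)|^{2}=\sum_{\xi'}|\wh H(\xi')\wh H(\xi'+\xi)|^{2}\leq\|H\|_{U^{2}}^{4}$, which gives the first bound.

For \eqref{A-b} with $p=2$, write
\[\Delta_{t}H=\Delta_{t}F-F\,\ov{L(\cdot+t)}-L\,\ov{F(\cdot+t)}+\Delta_{t}L.\]
At each $\xi$, one of the four terms has a Fourier coefficient of size at least $|A(t,\xi)|/4$. So it suffices to prove the bound for each term, with $\lambda/4$ in place of $\lambda$. For the last term we use $\E_{t}\|\Delta_{t}L\|_{2}^{2}=\|L\|_{2}^{4}\lesssim1$. For the middle terms we apply Lemma \ref{restr} with $\mu$ a translate of $\nu$, using \eqref{H1} and \eqref{Lq}. For the first term with $(t,q)\leq R^{2}$ we apply it with $\mu=\Delta_{t}\nu$, using \eqref{H2}. These applications are valid because \eqref{range} gives
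\[R^{2}Q^{-1/2}\leq\lambda^{2}Q^{-2\kappa}.\]
Lastly, let $g>R^{2}$ divide $q$. We have $(t,q)=g$ for a proportion at most $1/g$ of the residues $t$, and for these $\|\Delta_{t}F\|_{2}^{2}\lesssim R^{2}(1+Rg^{1/2}Q^{-1/2})$ by \eqref{H2}. Their contribution is $\lesssim1$, and we sum over $g\mid q$.

We turn to the fourth powers. If $(t,q)\leq Q/R^{2}$, then $|A(t,\xi)|\leq\|\Delta_{t}H\|_{1}\lesssim1$ by \eqref{H2} and \eqref{Lq}, so the bounds for squares suffice. The remaining $t$ form a proportion $\lesssim R^{2}/Q\leq R^{-6}$ of the residues. For them it is enough to use
\begin{equation}\label{A-triv}
|A(t,\xi)|\leq\|H\|_{2}^{2}\lesssim R,\qquad\sum_{\xi}|A(t,\xi)|^{2}\leq\|H\|_{4}^{4}\lesssim R^{3},
\end{equation}
which hold for all $t$.
\end{proof}

\begin{lem}\label{split}
There is a decomposition $\G=\G^{(1)}+\dots+\G^{(4)}$ satisfying the following bounds, in the sense of $\lesssim$:
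\[\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
i&1&2&3&4\\ \hline
\|\G^{(i)}\|_{2}^{2}&R^{-2}Q^{-\kappa/2}&R^{-11/8}&R^{-1}&1\\
\|\G^{(i)}\|_{*}^{4}&R^{-2}&R^{-3}&R^{-13/4}&R^{-4}Q^{-2\kappa}
\end{array}\]
\end{lem}

\begin{proof}
Let $\G^{(1)}$ be the part of \eqref{Gdef} in which $\xi$ has denominator less than $R$. Assign the other terms to $\G^{(2)}$, $\G^{(3)}$ or $\G^{(4)}$ according as
\[|A_{q}(t,\xi)|\geq R^{-1/8},\qquad\lambda\leq|A_{q}(t,\xi)|<R^{-1/8},\qquad|A_{q}(t,\xi)|<\lambda.\]
By Lemma \ref{avg} and \eqref{A-triv} we have $\|G_{t}^{(i)}\|_{2}^{2}\lesssim R^{3}$ for all $t$. Given the first row of the table, it follows that $\|\G^{(i)}\|_{*}^{4}-\|\G^{(i)}\|_{U^{2}}^{4}\lesssim R^{4}/Q\leq R^{-4}Q^{-8\kappa}$. So we may prove the second row with the $U^{2}$ norm instead.

\smallskip\noindent$\bullet$ $i=1$.
Split the denominators into dyadic ranges $[T,2T)$. Each range contains $\lesssim T$ elements of $\Xi_{q}$, so both bounds follow from Lemma \ref{avg} and \eqref{A-a}.

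\smallskip\noindent$\bullet$ $i=2$.
The $U^{2}$ bound follows from Lemma \ref{avg} with $T=R$ and \eqref{A-b}. For the $L^{2}$ bound we also use periodicity in $t$. For $\xi\in\Xi_{q}$ of denominator at least $R$, let $f_{q,\xi}(t)=|A_{q}(t,\xi)|$ if $|t|\leq3M$ and $|A_{q}(t,\xi)|\geq R^{-1/8}$, and let $f_{q,\xi}(t)=0$ otherwise. Summing only over such frequencies, we have
\begin{equation}\label{G2}
\|\G^{(2)}\|_{2}^{2}\ll M\int_{0}^{1}\E_{q}\E_{q'}\sum_{\xi,\xi'}\omega(\theta-\xi)\omega(\theta-\xi')\,\frac{1}{M}\sum_{t}f_{q,\xi}(t)f_{q',\xi'}(t)\,d\theta.
\end{equation}
Write $f=f_{q,\xi}$ and $f'=f_{q',\xi'}$. Since $f'$ agrees on $[-3M,3M]$ with a $q'$-periodic function,
\[\frac{1}{M}\sum_{t}f(t)f'(t)\ll\|\Pi_{q'}f\|_{2}\|f'\|_{2}\leq R^{3/8}\|\Pi_{q'}f\|_{2}^{2}+R^{-3/8}\|f'\|_{2}^{2}.\]
Now $\|\Pi_{q'}f\|_{2}^{2}=(q'/M)\|f\|_{2}^{2}+V_{q'}$, where $V_{q'}=q'M^{-2}\sum_{s\neq0}\sum_{t}f(t)f(t+q's)\geq0$. By \eqref{div} and \eqref{A-a},
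\[\E_{q'}V_{q'}\lesssim\|f\|_{1}^{2}\leq R^{1/4}\|f\|_{2}^{4}\lesssim R^{-7/4}\|f\|_{2}^{2}.\]
We insert these bounds into \eqref{G2}, using $\sum_{\xi'}\omega(\theta-\xi')\ll1$ for the term $V_{q'}$, and \eqref{farey} with $T=R$ for the other two. By \eqref{A-b}, this gives
\[\|\G^{(2)}\|_{2}^{2}\lesssim\big(R^{3/8}(R^{-2}+R^{-7/4})+R^{-3/8}R^{-1}\big)\E_{q}\sum_{\xi}\|f_{q,\xi}\|_{2}^{2}\lesssim R^{-11/8}.\]

\smallskip\noindent$\bullet$ $i=3$.
Here $|A_{q}|^{4}\leq R^{-1/4}|A_{q}|^{2}$, so both bounds follow from Lemma \ref{avg} with $T=R$ and \eqref{A-b}.

\smallskip\noindent$\bullet$ $i=4$.
By Lemma \ref{pair} and \eqref{Hq},
\[\|\G\|_{2}^{2}=\E_{q}\E_{q'}\Big|\frac{1}{M}\sum_{m}w(m)^{2}H_{q}(m)\ov{H_{q'}(m)}\Big|^{2}\lesssim1.\]
Hence $\|\G^{(4)}\|_{2}\lesssim1$ by the triangle inequality. Lemma \ref{avg} gives $\sup|\wh{G_{t}^{(4)}}|\ll\lambda/R$, and so $\|\G^{(4)}\|_{U^{2}}^{4}\lesssim\lambda^{2}R^{-2}$, as required.
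\end{proof}

\subsection{The fourth moment}

\begin{proof}[Proof of Proposition \ref{key}]
By \eqref{target} and \eqref{E-M}, it suffices to show that $\mathcal{M}\lesssim R^{-1}Q^{-\kappa/16}$. Bounding $q/M$ by $2/R$ and then expanding the fourth power, we have
\[\mathcal{M}\ll\frac{1}{R^{3}}\sum_{|r_{1}|,|r_{2}|,|r_{3}|\leq3R}|\Theta_{r}|,\qquad\Theta_{r}=\frac{1}{MQ}\sum_{m}\sum_{y\sim Q}D(m)D(m+r_{1}y)\ov{D(m+r_{2}y)D(m+r_{3}y)}.\]
We sort the terms by the number of distinct values among $0,r_{1},r_{2},r_{3}$, and use Lemma \ref{Dnorms}. The term with one value contributes $\ll R^{-3}\|D\|_{4}^{4}\lesssim R^{-3/2}$. By \eqref{div} and the inequality $\|D\|_{3}^{3}\leq\|D\|_{2}\|D\|_{4}^{2}$, the terms with two values contribute
\[\lesssim R^{-2}\big(\|D\|_{2}^{4}+\|D\|_{3}^{3}\|D\|_{1}\big)\lesssim R^{-5/4}.\]
For the terms with three values, we translate $m$ so that the repeated value is $0$, and apply \eqref{three-a} with $|X|=|D|^{2}$. They contribute $\lesssim R^{-1}\|D\|_{4}^{2}\|D\|_{*}^{2}\lesssim R^{-5/4}$. All of this is acceptable, since $R\geq Q^{\kappa}$.

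Now let $r\in\mathcal{R}$. In the last three factors of $\Theta_{r}$ we write $D=\E_{q_{i}}wH_{q_{i}}$ with independent moduli $q_{1},q_{2},q_{3}$, and apply Cauchy--Schwarz in the variables $m,q_{1},q_{2},q_{3}$. When the square of the sum over $y$ is expanded, the average over the moduli factors, and we obtain
\begin{equation}\label{interchange}
|\Theta_{r}|^{2}\leq\frac{\|D\|_{2}^{2}}{Q}\sum_{|h|\leq Q}\Lambda_{r}\big(G_{r_{1}h},\ov{G_{r_{2}h}},\ov{G_{r_{3}h}}\big).
\end{equation}
We average this over $r\in\mathcal{R}$. By \eqref{div} and \eqref{Hq}, the term $h=0$ gives
\[\lesssim Q^{-1}\|G_{0}\|_{\infty}\|G_{0}\|_{1}^{2}\lesssim R^{9/2}Q^{-1}\leq R^{-7/2}.\]
For $h\neq0$ we decompose each of the three families by Lemma \ref{split} and apply \eqref{three-b}. By symmetry, we may give the $L^{2}$ norm to a factor whose index $i$ is least. The bounds in the second row of the table decrease with $i$, so for $i=1,2,3,4$ we obtain
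\[R^{-2}Q^{-\kappa/4},\qquad R^{-11/16-3/2},\qquad R^{-1/2-13/8},\qquad R^{-2}Q^{-\kappa}\]
respectively. Each of these is at most $R^{-2}Q^{-\kappa/8}$. Cauchy--Schwarz now gives $R^{-3}\sum_{r\in\mathcal{R}}|\Theta_{r}|\lesssim R^{-1}Q^{-\kappa/16}$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bilinear}]
Take $M=\lceil2x/N\rceil$ and $\kappa=\varepsilon$. Then \eqref{range} holds for large $x$, and $Q/N\leq Rx^{2\delta}\lesssim R$. For $(n,q)=1$ we have
\begin{equation}\label{orth}
\sum_{\substack{\chi\md q\\ \chi\ \mathrm{primitive}}}\chi(n)=\sum_{d\mid(q,n-1)}\mu(q/d)\phi(d).
\end{equation}
This gives the trivial bound $E^{*}(\alpha*\beta;q)\ll x^{1+o(1)}/q$. Only $O(Qx^{-\delta/2})$ moduli $q\sim Q$ have powerful part larger than $x^{\delta}$, so we may discard them.

For any other $q$, let $a$ attain the maximum in $E^{*}(\alpha*\beta;q)$, and set
\[\Phi_{q}(m)=\frac{1}{N}\sum_{\chi\ \mathrm{primitive}}\ov\chi(a)\chi(m)\sum_{n}\beta(n)\chi(n).\]
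The Fourier coefficients of a primitive character modulo $q$ are supported on fractions of denominator $q$. Hence
\[E^{*}(\alpha*\beta;q)=\frac{MN}{\phi(q)}\big|\langle\Pi_{q}^{*}\alpha_{1}+\Pi_{q}\alpha_{2},\ov{\Phi_{q}}\rangle\big|.\]
By \eqref{orth},
\[|\Phi_{q}(m)|\leq\sum_{d\mid q}\frac{d}{N}\#\{1\leq n\leq N:mn\equiv a\md d\}.\]
Replacing $d$ by its largest squarefree divisor loses a factor at most $x^{\delta}$. So by Lemma \ref{weil} each summand is at most $x^{\delta}$ times an admissible weight. Let $\nu_{q}$ be the one among these $\tau(q)$ weights that has the largest inner product with $|\Pi_{q}^{*}\alpha_{1}|+|\Pi_{q}\alpha_{2}|$, and let $\nu_{q}=0$ for discarded $q$. Proposition \ref{key} shows that the remaining moduli contribute $\lesssim xQ^{-\varepsilon/256}$, which is $\ll x^{1-\delta}$ when $\delta$ is small enough.
\end{proof}

\section{A prime-detecting minorant}

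We now construct a minorant for the primes to which Theorem \ref{bilinear} applies. Let $0<\varepsilon<1/200$ be a small absolute constant, and put
\[X_{1}=x^{7/16+\varepsilon},\qquad X_{2}=x^{1/2-\varepsilon},\qquad y=\frac{x}{2X_{1}^{2}},\qquad z=x^{1/20}.\]
Thus $X_{1}z\leq X_{2}$ and $y^{4}>X_{1}$. For squarefree $d\leq X_{1}$ with $P^{-}(d)>z$, write $d=d_{1}d_{2}$ with $P^{+}(d_{1})\leq y<P^{-}(d_{2})$. Let $g(d)$ be $\mu(d_{1})$, $-\mu(d_{1})$ or $\frac27\mu(d_{1})$ according as $d_{2}$ has $0$, $1$ or $2$ prime factors. In all other cases let $g(d)=0$.

We also fix upper bound sieve weights $\lambda^{+}_{d}$ supported on $d\leq x^{1/40}$, with
\[\lambda_{1}^{+}=1,\qquad|\lambda_{d}^{+}|\leq1,\qquad\varpi:=1*\lambda^{+}\geq0,\qquad\sum_{d}\frac{\lambda_{d}^{+}}{d}\ll\frac{1}{\log x};\]
see \cite[Lemma 6.3]{IK}. For $x/2<n\leq x$, define
\[\sigma(n)=\one_{P^{-}(n)>z}\sum_{d\mid n}g(d),\qquad\rho_{1}(n)=\sum_{\substack{lm=n\\ X_{2}<l\leq x^{1/2}}}\varpi(l)\varpi(m).\]
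Let $\rho_{0}(n)=\sigma(n)$ if $n$ has no divisor in $(X_{1},X_{2}]$, and $\rho_{0}(n)=0$ otherwise. All these functions are taken to vanish outside $(x/2,x]$. Note that $|\sigma|\leq2^{20}$. Our minorant is
\[\rho=\rho_{0}-2^{20}\rho_{1}.\]

\begin{prop}\label{mass}
We have $\rho(n)\leq1$ for prime $n$, and $\rho(n)\leq0$ for all other $n$. If $\varepsilon$ is sufficiently small and $x$ is large, then $\sum_{n}\rho(n)\geq x/(40\log x)$.
\end{prop}

\begin{proof}
Let $\mathcal{U}$ be the set of $n\in(x/2,x]$ with no divisor in $(X_{1},n/X_{1})$. On $\mathcal{U}$ we have $\rho_{0}=\sigma$. If $n\notin\mathcal{U}$ and $\rho_{0}(n)\neq0$, then $P^{-}(n)>z$ and $n$ has a divisor in $(X_{2},x^{1/2}]$, so $\rho_{1}(n)\geq1$. Therefore
\begin{equation}\label{sandwich}
\sigma\one_{\mathcal{U}}-2^{21}\rho_{1}\leq\rho\leq\sigma\one_{\mathcal{U}}.
\end{equation}
The properties of $\lambda^{+}$ give $\sum_{n}\rho_{1}(n)\ll\varepsilon x/\log x$ for large $x$, with an absolute implied constant.

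Let $n\in\mathcal{U}$ with $P^{-}(n)>z$. If $n$ is prime, then $\sigma(n)=1$. Suppose that $n$ has a prime factor $p\leq y$, and let $d\mid n$ with $p\nmid d$. If $d\leq X_{1}$, then $dp<n/X_{1}$ and hence $dp\leq X_{1}$. So $g(dp)=-g(d)$ in all cases, and $\sigma(n)=0$.

Suppose finally that $n$ is composite and $P^{-}(n)>y$. Then $n$ has at most seven prime factors, since otherwise the product of the four smallest would lie in $(X_{1},n^{1/2}]$. Let $\ell_{j}$ be the number of divisors $d\leq X_{1}$ of $n$ that are products of $j$ distinct primes. Then $1\leq\ell_{1}\leq7$, and
\[\sigma(n)=1-\ell_{1}+\tfrac27\ell_{2}\leq1-\ell_{1}+\tfrac17\ell_{1}(\ell_{1}-1)\leq0.\]
This proves the first assertion.

By the prime number theorem, $\sum_{n\in\mathcal{U}}\sigma(n)=(1-\mathcal{I}(\varepsilon)+o(1))x/(2\log x)$, where
\[\mathcal{I}(\varepsilon)=\sum_{k=2}^{7}\frac{1}{k!}\int\Big(\ell_{1}-1-\frac27\ell_{2}\Big)\frac{dt_{1}\cdots dt_{k-1}}{t_{1}\cdots t_{k}}.\]
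Here $t_{1}+\dots+t_{k}=1$, each $t_{i}\geq1/8-2\varepsilon$, and every subsum of the $t_{i}$ is either \emph{light} (at most $7/16+\varepsilon$) or \emph{heavy} (at least $9/16-\varepsilon$). The numbers $\ell_{1}$ and $\ell_{2}$ count the light coordinates and the light pairs. By dominated convergence, $\mathcal{I}(\varepsilon)\to\mathcal{I}(0)$ as $\varepsilon\to0$. In view of \eqref{sandwich}, it suffices to prove that $\mathcal{I}(0)<0.95$.

We call $\ell_{1}-1-\frac27\ell_{2}$ the weight; it vanishes for $k=2$. The function $1/(t_{1}\cdots t_{k})$ is convex, and hence at most $8^{k}/(9-k)$ on our domain.

\smallskip\noindent$\bullet$ $k=3$.
If all coordinates are light, the weight is $2$. As $1/(t_{1}t_{2}t_{3})=\sum_{i<j}1/(t_{i}t_{j})$, the contribution is
\[\int_{2}^{7}\log\Big(\frac{7}{9-v}\Big)\frac{dv}{v}=\log\tfrac79\log\tfrac72+\mathrm{Li}_{2}(\tfrac79)-\mathrm{Li}_{2}(\tfrac29)<0.481,\]
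the three terms being $-0.3148\ldots$, $1.0309\ldots$ and $-0.2359\ldots$\,. If one coordinate is heavy, the weight is $5/7$, and the contribution is
\[\frac57\int_{1/4}^{7/16}\frac{\log(8s-1)}{s(1-s)}\,ds\leq\frac57\Big(\frac53\log\frac52-1\Big)\log\frac73<0.320.\]
Here we used Chebyshev's integral inequality, as $\log(8s-1)$ increases and $1/(s(1-s))$ decreases.

\smallskip\noindent$\bullet$ $k=4$.
If one coordinate is heavy, the weight is $8/7$, and the other three lie in a simplex of volume $16^{-3}/6$. This contributes at most $\frac87\cdot\frac{4}{4!}\cdot\frac{16^{-3}}{6}\cdot8^{3}\cdot\frac{16}{9}<0.008$.

Otherwise, exactly one of any two complementary pairs is light, and the weight is $15/7$. The three light pairs form a triangle or a star, and each shape has four possible positions. For a triangle on $\{1,2,3\}$, the domain is the tetrahedron whose vertices are $(7,7,7,11)/32$ and the three points obtained from $(5,2,2,7)/16$ by permuting the first three coordinates. Its volume is $\frac23(3/32)^{3}$. By convexity, the mean of $1/(t_{1}\cdots t_{4})$ over it is at most the mean over the vertices, which is less than $421$. So the triangles contribute at most
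\[\tfrac{15}{7}\cdot\tfrac{4}{4!}\cdot\tfrac23\big(\tfrac{3}{32}\big)^{3}\cdot421<0.083.\]
For a star centred at $4$, the vertices are $(9,9,9,5)/32$ and the three points obtained in the same way from $(5,5,4,2)/16$. The volume is $\frac23\cdot32^{-3}$ and $1/(t_{1}\cdots t_{4})<328$, so the stars contribute less than $0.003$.

\smallskip\noindent$\bullet$ $k=5$.
All coordinates are light. Any two heavy pairs intersect, so there are at most four of them, and the weight is at most $16/7$. If some pair is heavy, then the three smallest coordinates have sum at most $7/16$, and the two largest have a sum $s\in[9/16,5/8]$. Since $\int_{1/8}^{s/2}dt/(t(s-t))\leq\frac{16}{9}\log4$, ordering the coordinates shows that this case contributes at most
\[\frac{16}{7}\cdot\frac{16^{-3}}{36}\cdot8^{3}\cdot\frac{16}{9}\log4<0.020.\]
If no pair is heavy, the weight is $8/7$. Summing $t_{i}+t_{j}\leq7/16$ over $j\neq i$ gives $t_{i}\leq1/4$. So the domain has volume at most $4^{-4}/4!$, and the contribution is less than $0.013$.

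\smallskip\noindent$\bullet$ $k=6,7$.
Ignoring the condition on subsums, the contribution is at most
\[\sum_{k=6}^{7}\frac{k-1}{k!}\cdot\frac{(1-k/8)^{k-1}}{(k-1)!}\cdot\frac{8^{k}}{9-k}<0.005.\]
Adding these bounds gives $\mathcal{I}(0)<0.933$.
\end{proof}

It remains to show that $\rho$ is well distributed. Put
\[E(f;q)=\max_{(a,q)=1}\Big|\sum_{n\equiv a\md q}f(n)-\frac{1}{\phi(q)}\sum_{(n,q)=1}f(n)\Big|.\]

\begin{prop}\label{distr}
Fix $\varepsilon$ as in Proposition \ref{mass}, and then fix $\delta>0$ sufficiently small. For every $A>0$,
\[\sum_{q\leq2x^{1/2+\delta}}E(\rho;q)\ll_{A}\frac{x}{(\log x)^{A}},\qquad\sum_{\substack{x^{1/2}<q\leq2x^{1/2+\delta}\\ q\ \mathrm{prime}}}E(\rho;q)\ll x^{1-\delta/4}.\]
\end{prop}

\begin{proof}
We first treat $\rho_{1}$. Let $(a,q)=1$. By completion and Weil's bound for Kloosterman sums \cite[Corollary 11.12]{IK}, the number of solutions of $lm\equiv a\md q$ in a box $I\times J$ is
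\[\frac{\phi(q)}{q^{2}}|I||J|+O\Big(q^{o(1)}\Big(q^{1/2}+\frac{|I|+|J|}{q}\Big)\Big).\]
Expanding both factors $\varpi$ expresses $\rho_{1}$ through at most $x^{1/20}$ regions
\[X_{2}<d_{1}l\leq x^{1/2},\qquad x/2<d_{1}d_{2}lm\leq x,\]
and only those with $(d_{1}d_{2},q)=1$ matter. We cut the range of $l$ into intervals of ratio at most $1+x^{-1/8}$, and compare each of the $O(x^{1/8}\log x)$ resulting strips with an inner and an outer box. This counts the points of a region with $lm$ in a given reduced class, with a main term independent of the class and an error $O(x^{9/10}/q)$. Hence $E(\rho_{1};q)\ll x^{19/20}/q$ for all $q\leq2x^{1/2+\delta}$, which is acceptable.

We turn to $\rho_{0}$. Grouping characters by conductor gives
\[E(\rho_{0};q)\leq\sum_{\substack{fk=q\\ f>1}}\frac{1}{\phi(k)}E^{*}(\rho_{0}\one_{(\cdot,k)=1};f).\]
So we fix $k\leq x$ and bound the sum of $E^{*}(\rho_{0}\one_{(\cdot,k)=1};f)$ over $1<f\leq2x^{1/2+\delta}$, uniformly in $k$. Let $B$ be large in terms of $A$.

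Suppose first that $f\leq(\log x)^{B}$, and write $n=pm$ with $p=P^{+}(n)>z$. The terms with $p\mid km$ number $O(x/z)$. For fixed $m$, the function $p\mapsto\rho_{0}(pm)$ is bounded, and constant on each of $O(1)$ intervals. The Siegel--Walfisz theorem therefore shows that these $f$ contribute $\ll_{A}x(\log x)^{-A-1}$.

For larger $f$ we decompose $\rho_{0}=\sigma-(\sigma-\rho_{0})$. For $x/2<n\leq x$ we have
\[\sigma(n)=\sum_{\substack{dlm=n\\ P^{+}(l)\leq z}}g(d)\mu(l).\]
Consider the terms with $dl\leq X_{1}$. For fixed $d$ and $l$, the variable $m$ runs over an interval $I$. If $c\mid f$, then each reduced class modulo $c$ contains $|I|\phi(kf)/(kf\phi(c))+O(\tau(kf))$ integers $m\in I$ coprime to $kf$. The main terms cancel in \eqref{orth}, because $f>1$. So these terms contribute $\ll X_{1}x^{o(1)}$ for each $f$, and $O(x^{19/20})$ in total.

In the terms with $dl>X_{1}$, write $l=p_{1}\cdots p_{r}$ with $p_{1}>\dots>p_{r}$, and let $s$ be least with $n_{1}=dp_{1}\cdots p_{s}>X_{1}$. Then $n_{1}\leq X_{1}z\leq X_{2}$. The variables making up $n_{1}$ are linked to those making up $n_{2}=p_{s+1}\cdots p_{r}m$ only by the inequalities $P^{+}(p_{s+1}\cdots p_{r})<p_{s}$ and $x/2<n_{1}n_{2}\leq x$.

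The function $\sigma-\rho_{0}$ has a similar form. It is supported on products $p_{1}\cdots p_{r}$ with $z<p_{1}\leq\dots\leq p_{r}$ and $r<20$. We split into $O(1)$ cases according to $r$ and to which of the inequalities
\[p_{i}<p_{i+1},\qquad p_{i}\leq y,\qquad\prod_{i\in J}p_{i}\leq X_{1},\qquad\prod_{i\in J}p_{i}\leq X_{2}\qquad(J\subseteq\{1,\dots,r\})\]
hold. In each case $\sigma-\rho_{0}$ is constant, and if it is non-zero then a specified subproduct $n_{1}$ lies in $(X_{1},X_{2}]$. We let $n_{2}$ be its cofactor.

In both situations we restrict to $N/2<n_{1}\leq N$ and $n_{2}\leq2x/N$, with $X_{1}\leq N\leq X_{2}$. We then remove the $O(1)$ inequalities linking the two groups of variables by the truncated Perron formula, as in \cite[Chapter 3]{Har}. At the cost of a factor $(\log x)^{O(1)}$, this leaves convolutions $\alpha*\beta$ supported as in Theorem \ref{bilinear}. Their coefficients are bounded by a fixed power of $\tau$, include the condition of coprimality to $k$, and do not depend on $f$. The multiplicative large sieve \cite[Theorem 7.13]{IK} gives
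\[\sum_{f\sim Q}E^{*}(\alpha*\beta;f)\ll\big(Qx^{1/2}+xN^{-1/2}+xQ^{-1}\big)(\log x)^{O(1)},\]
which suffices for $(\log x)^{B}\leq Q\leq x^{1/2-\delta}$. For $x^{1/2-\delta}\leq Q\leq x^{1/2+\delta}$, Theorem \ref{bilinear} gives the bound $x^{1-\delta/3+o(1)}$. This proves the first estimate. For prime $q>x^{1/2}$ only the conductor $f=q$ occurs, and every bound used in that range saves a power of $x$. This proves the second.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{count}}

Let $\delta$ be as in Proposition \ref{distr}, and let $q\sim Q$ with $Q\leq x^{1/2+\delta}$. An integer $n\in(x/2,x]$ with $(n,q)>1$ is composite, so $\rho(n)\leq0$. Hence Proposition \ref{mass} gives, for every $a$ coprime to $q$,
\[\pi(x;q,a)\geq\sum_{n\equiv a\md q}\rho(n)\geq\frac{x}{40\,\phi(q)\log x}-E(\rho;q).\]
If the conclusion of Theorem \ref{count} fails for $q$, it follows that $E(\rho;q)\geq x/(400Q\log x)$. By Proposition \ref{distr}, this happens for $O_{A}(Q(\log x)^{-A})$ moduli $q\sim Q$, which proves Theorem \ref{count}.

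Now let $Q$ be large, and define $x$ by $Q=x^{1/2+\delta}$, so that $x\leq Q^{2-\delta}$. Every $q\sim Q$ that is not exceptional in Theorem \ref{count} satisfies $P(a,q)\leq q^{2-\delta}$ for all $a$ coprime to $q$. By the second estimate of Proposition \ref{distr}, the number of exceptional primes $q\sim Q$ is $\ll Qx^{-\delta/4}\log x\ll Q^{1-\delta/4}$. Summing over dyadic ranges, we obtain Theorem \ref{main} with $\delta/4$ in place of $\delta$.\qed

\end{document}
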